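\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage[authoryear]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dist}{\operatorname{dist}}

\title{Can the classical lattice quantizers be improved\\ by moving their points?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The body-centered cubic lattice, $D_4$, $E_8$ and the Leech lattice are the classical candidates for optimal quantizers in dimensions 3, 4, 8 and 24. We prove that all four are strict local minimizers of mean squared error when their points may move independently of one another. Every periodic deformation that preserves density and has small strain raises the error, unless it is a rigid motion. The permitted strain and the quadratic lower bound on the increase do not depend on the period. In dimensions 4, 8 and 24 the same holds for every smooth concave function of squared distance with positive derivative, and hence for the error probability on the Gaussian channel at every noise level. This settles the local form of the optimal quantizer problem in these dimensions. The global form remains open.
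\end{abstract}

\section{Introduction}

A quantizer replaces each point of $\R^d$ by the nearest element of a discrete set. Finding the set of given density with the smallest mean squared error is a basic problem in data compression, spatial sampling and facility location. \citet{gersho} conjectured that the cells of an optimal quantizer are asymptotically congruent. In the plane the hexagonal lattice is optimal \citep{fejestoth}, and no optimal quantizer has been identified in any higher dimension. The body-centered cubic lattice (BCC) is expected to be optimal for $d=3$. The lattices $D_4$ and $E_8$ and the Leech lattice $\Lambda_{24}$ are the corresponding candidates for $d=4$, $8$ and $24$ \citep[Chapter 2]{splag}. A first question about any such candidate is whether a small rearrangement of its points can lower the error. Comparisons among lattices cannot answer it, because a lattice has finitely many degrees of freedom and a point set has $d$ for each point. We answer this question for all four candidates: no small rearrangement helps.

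We begin by writing the second-order change in the error in terms of differences between the displacements of neighboring points. Each difference contributes two terms of opposite sign. Stretching the segment between two neighbors raises the error. Shearing it lowers the error, with a weight equal to the variance of the Voronoi facet that separates them. Local optimality thus depends on whether a displacement can shear much while stretching little.

We then show that every simplex with vertices in the lattice limits this ratio, at all wavelengths at once. For a regular $m$-simplex with squared edge length $\ell$, stretching dominates if the mean squared radius of the facet is below $\frac{\ell}{4}\cdot\frac{m-1}{m+1}$. Both $E_8$ and $\Lambda_{24}$ contain a regular simplex of full dimension whose edges are minimal vectors. For these lattices the threshold equals the mean squared radius of the ball in which the covering radius confines the facet. No integral over the Leech cell has to be computed. Two further simplices handle $D_4$ and BCC, and a triangle handles the second class of Leech facets.

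Our results are local. We do not prove that any of these lattices is a global optimum, and we do not compute the size of the neighborhood.

The closest earlier results compare lattices with other lattices. \citet{barnessloane} proved that BCC is the best lattice quantizer in dimension three (see also \citealp{bourne}), and \citet{liu2026} proved that $D_4$ is the best in dimension four. In general dimension, \citet{zamirfeder} and \citet{agrellallen} showed that optimal and locally optimal lattices have isotropic quantization error, a necessary condition that $E_8$ and $\Lambda_{24}$ satisfy by symmetry. Non-lattice competitors matter: \citet{agrelleriksson} found such quantizers that beat the best lattices then known in dimensions seven and nine. For general point sets in dimension three, \citet{duwang} give numerical evidence for BCC and \citet{choksilu} bound the complexity of optimal cells. We know of no earlier proof of local optimality against non-lattice perturbations of arbitrary period in any dimension above two. \citet{caglioti} study perturbations of the hexagonal lattice.

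For energies given by a pair potential, \citet{coulangeon} proved local optimality of $D_4$, $E_8$ and $\Lambda_{24}$ among periodic sets, and \citet{ckmrv} proved universal optimality of the last two. Quantization error is not a sum over pairs, so those theorems do not apply to it.

Several of our tools are standard. The Hessian of the error of a finite quantizer goes back to \citet{iri}, and its continuity was studied by \citet{liu2009}. Passing from positivity at every wavelength to a neighborhood that is uniform in the size of the system is familiar from the theory of crystals \citep{eming,hudsonortner}. The identity behind Proposition \ref{prop:simplex} expresses the fact that squared Euclidean distance has negative type \citep{schoenberg}. What we add is the comparison between facet variances and inscribed simplices.

\section{Distortion near a lattice}

This section states the main result and reduces it to an inequality for differences. Proofs are collected in Appendix \ref{app:proofs}.

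\subsection{Setup}

Let $d\ge 3$. A \emph{loss} is a function $\psi\in C^2([0,\infty))$ with $\psi'>0$. The \emph{distortion} of a periodic set $Y\subset\R^d$ is
\[
D(Y)=\lim_{R\to\infty}\frac1{|B_R|}\int_{B_R}\psi\big(\dist(z,Y)^2\big)\,dz ,
\]
where $B_R$ is the centered ball of radius $R$. Mean squared error is the case $\psi(t)=t$.

Let $\Lambda$ be a lattice with Voronoi cell $V$, covering radius $\mu$ and orthogonal automorphism group $G$. Let $\cR$ be the set of vectors $n\in\Lambda$ for which $V$ and $V+n$ share a facet. This set is finite and generates $\Lambda$. The reflection $z\mapsto n-z$ exchanges the two cells, so their common facet is $n/2+F_n$, where $F_n\subset n^\perp$ is a convex polytope with $F_n=-F_n$.

\subsection{Definitions: deformations, differences and strain}

For a function $u$ on $\Lambda$, write $\Delta_nu(x)=u(x+n)-u(x)$. We call $u$ periodic if it is invariant under some sublattice of finite index, and we write $\Av$ for the average over one period. A \emph{periodic deformation} of $\Lambda$ is a map
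\[
y(x)=Ax+u(x),\qquad \det A=1,\quad u:\Lambda\to\R^d\text{ periodic}.
\]
Its \emph{strain} is
\[
\|y\|=\max_{x\in\Lambda,\ n\in\cR}|\Delta_ny(x)-n| .
\]
When the strain is small, $y$ is injective and $y(\Lambda)$ has the same density as $\Lambda$. Only relative displacements of neighbors are restricted, so individual points may move arbitrarily far. We measure the non-affine part of $y$ by
\[
N(u)=\sum_{n\in\cR}\Av|\Delta_nu|^2 .
\]

\begin{theorem}\label{thm:main}
Suppose that either
\begin{enumerate}[(i)]
\item $\Lambda$ is BCC and $\psi(t)=t$, or
\item $\Lambda$ is $D_4$, $E_8$ or $\Lambda_{24}$ and $\psi$ is a concave loss.
\end{enumerate}
There are $\varepsilon,c>0$, depending only on $\Lambda$ and $\psi$, such that every periodic deformation with $\|y\|\le\varepsilon$ satisfies
\[
D(y(\Lambda))\ \ge\ D(\Lambda)+c\big(|A^\top A-I|^2+N(u)\big).
\]
In particular, $D(y(\Lambda))>D(\Lambda)$ unless $y$ is a rigid motion.
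\end{theorem}

Because $\varepsilon$ does not depend on the period, the theorem also has a version for aperiodic perturbations, which we give in Section \ref{sec:implications}.

\subsection{What does moving the points cost to second order?}

For $n\in\cR$, let $\Psi_n(v)=\psi'(|n|^2/4+|v|^2)$. Define the weight and the covariance form of the facet by
\[
a_n=\frac1{|n|}\int_{F_n}\Psi_n(v)\,dv,\qquad
C_n(\delta)=\frac{\int_{F_n}(v\cdot\delta)^2\,\Psi_n(v)\,dv}{\int_{F_n}\Psi_n(v)\,dv},
\]
and put
\begin{equation}\label{eq:K}
K_n(\delta)=a_n\Big(\underbrace{\tfrac14(n\cdot\delta)^2}_{\text{stretch}}-\underbrace{C_n(\delta)}_{\text{shear}}\Big),\qquad
Q(u)=\sum_{n\in\cR}\Av K_n(\Delta_nu).
\end{equation}

\begin{proposition}\label{prop:expansion}
Let $\Lambda$ be any lattice and $\psi$ any loss.
\begin{enumerate}[(i)]
\item For every $\eta>0$ there is $\varepsilon>0$ such that all periodic deformations with $\|y\|\le\varepsilon$ satisfy
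\[
\Big|D(y(\Lambda))-D(A\Lambda)-\frac{Q(u)}{2|V|}\Big|\le\eta N(u).
\]
\item The map $A\mapsto D(A\Lambda)$ is $C^2$ near $I$ on $\{\det A=1\}$. If $b\cdot k=0$, then
\[
\frac{d^2}{dt^2}\Big|_{t=0}D\big((I+t\,bk^\top)\Lambda\big)=\frac1{|V|}\sum_{n\in\cR}(k\cdot n)^2K_n(b).
\]
\end{enumerate}
\end{proposition}

Part (i) separates the effect of the linear map $A$ from that of the displacement $u$. Part (ii) shows that the same forms $K_n$ govern both effects. Each $K_n$ is negative on $n^\perp$, so the sign of $Q$ cannot be found one facet at a time. For $\mathbb Z^d$, for example, sliding one layer of points over the next causes no stretch, and $Q$ is negative.

\section{Stretch, shear and the choice of simplex}

Differences along the edges of a simplex are not independent. The next proposition turns this into an inequality.

\begin{proposition}\label{prop:simplex}
Let $x_0,\dots,x_m\in\Lambda$, and let $g_0,\dots,g_m\in\R^d$ sum to zero. For every periodic $u$,
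\[
-\sum_{i<j}\Av\big[(g_i\cdot\Delta_{x_j-x_i}u)\,(g_j\cdot\Delta_{x_j-x_i}u)\big]\ \ge\ 0 .
\]
\end{proposition}

For a regular simplex we take $g_i$ to point from the centroid to $x_i$ and average over $G$. The result has the same form as Eq.\ \eqref{eq:K}. It can be compared with Eq.\ \eqref{eq:K} through a single number, the trace $s_n$ of $C_n$, which is the weighted mean of $|v|^2$ over $F_n$.

\begin{corollary}[Regular simplex criterion]\label{cor:criterion}
Let $S\subset\cR$ be a $G$-orbit of vectors of squared length $\ell$, and suppose that the stabilizer of $n\in S$ acts irreducibly on $n^\perp$. Suppose further that $\Lambda$ contains a regular $m$-simplex with all edge vectors in $S$, and that
\[
s_n<\kappa:=\frac{\ell}{4}\cdot\frac{m-1}{m+1}\qquad(n\in S).
\]
Then there is $c>0$ such that $\sum_{n\in S}\Av K_n(\Delta_nu)\ge c\sum_{n\in S}\Av|\Delta_nu|^2$ for all periodic $u$.
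\end{corollary}

A simplex of higher dimension tolerates a wider facet. Table \ref{tab:criterion} shows that the criterion holds for every orbit of facets of $D_4$, $E_8$ and $\Lambda_{24}$ under every concave loss. The entries are verified in Appendix \ref{app:lattices}.

\begin{table}[ht]
\centering
\caption{The regular simplex criterion under a concave loss}\label{tab:criterion}
\begin{tabular}{lccccc}
\toprule
Lattice & $\ell$ & $\mu^2$ & $m$ & Threshold $\kappa$ & Facet moment\\
\midrule
$D_4$ & 2 & 1 & 3 & $1/4$ & $s_n\le 3/20$\\
$E_8$ & 2 & 1 & 8 & $7/18$ & $s_n<7/18$\\
$\Lambda_{24}$ & 4 & 2 & 24 & $23/25$ & $s_n<23/25$\\
$\Lambda_{24}$ & 6 & 2 & 2 & $1/2$ & $s_n<23/50$\\
\bottomrule
\end{tabular}
\end{table}

The facet vectors of BCC form no equilateral triangle. There we apply Proposition \ref{prop:simplex} to a tetrahedron with edges of two lengths, which lets the two kinds of facets compensate each other. Together these cases give the inequality from which Theorem \ref{thm:main} follows.

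\begin{proposition}\label{prop:coercive}
Under the assumptions of Theorem \ref{thm:main}, there is $c_0>0$ such that $Q(u)\ge c_0N(u)$ for every periodic $u$.
\end{proposition}

\begin{remark}[The threshold is sharp for $E_8$]
The roots of $E_8$ form a spherical $4$-design. For orthonormal $b$ and $k$, the sum in Proposition \ref{prop:expansion}(ii) is therefore a positive multiple of $\frac12\cdot\frac1{10}-\frac{s_n}{7}\cdot\frac9{10}$. This is negative exactly when $s_n>7/18$. Every facet contains a deep hole, so $s_n\to1/2$ for $\psi(t)=(1+t)^p$ as $p\to\infty$. Hence Theorem \ref{thm:main} fails for $E_8$ under sufficiently convex losses.
\end{remark}

\section{Implications for quantization and coding}\label{sec:implications}

\noindent\textbf{Aperiodic perturbations do not help either.} Cutting off a displacement far from the origin and repeating it periodically gives the following statement.

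\begin{corollary}\label{cor:aperiodic}
Under the assumptions of Theorem \ref{thm:main}, let $u:\Lambda\to\R^d$ satisfy $u(x)=o(|x|)$ and $|\Delta_nu|\le\varepsilon/2$ for all $n\in\cR$. Then $Y=\{x+u(x):x\in\Lambda\}$ satisfies
\[
\liminf_{R\to\infty}\frac1{|B_R|}\int_{B_R}\psi\big(\dist(z,Y)^2\big)\,dz\ \ge\ D(\Lambda).
\]
\end{corollary}

\bigskip

\noindent\textbf{$D_4$, $E_8$ and the Leech lattice are locally optimal codes at every noise level.} Use a periodic set $Y$ of density $1/|V|$ as a constellation for the channel with noise $N(0,\sigma^2I)$, as in \citet{poltyrev}. The average probability of correct nearest-point decoding is $|V|(2\pi\sigma^2)^{-d/2}(1-D(Y))$, where $D$ is computed with the concave loss $\psi(t)=1-e^{-t/(2\sigma^2)}$. For each $\sigma>0$, Theorem \ref{thm:main} shows that the three lattices are strict local maximizers of this probability among periodic constellations of the same density.

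\bigskip

\noindent\textbf{Constraints on the cells do not change the conclusion.} Any assignment of space to the points of $Y$ costs at least $D(Y)$, and the Voronoi cells of a lattice have equal volumes. Theorem \ref{thm:main} therefore also holds when all cells are required to have the same volume, which is the optimal transport version of the problem.

\bigskip

\noindent\textbf{A better quantizer would need a different local structure.} If a periodic set of the same density has smaller mean squared error than one of the four lattices, it is not a periodic deformation of that lattice with strain at most $\varepsilon$. Enlarging the periodic cell in a numerical search cannot reveal an improvement within that range.

\appendix

\section{Proofs for a general lattice}\label{app:proofs}

Constants $C$ depend only on $\Lambda$. We use the following standard fact. Let $P$ be an intersection of finitely many half-spaces that depend smoothly on a parameter and have pairwise distinct boundary hyperplanes. Let $g$ be $C^1$ in the point and the parameter, with support in a fixed ball. Then $\int_Pg$ is $C^1$ in the parameter, and
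\begin{equation}\label{eq:transport}
\Big(\int_Pg\Big)'=\int_Pg'+\sum_{\text{facets }F}\int_Fg\cdot(\text{outward normal velocity}).
\end{equation}
To see this, move one hyperplane at a time. Each partial derivative is an integral over that hyperplane. It is continuous by dominated convergence, because the other hyperplanes meet this one in null sets.

\subsection{Proof of Proposition \ref{prop:expansion}}

\begin{proof}
\emph{Step 1: the distortion is an average of a local function of differences.} Since $\cR$ generates $\Lambda$, each $m\in\Lambda$ is a sum of at most $C|m|$ elements of $\cR$. Thus $|\Delta_my-m|\le C\|y\||m|$. Averaging gives $|Am-m|\le C\|y\||m|$, and so $|\Delta_mu|\le 2C\|y\||m|$. Take $\|y\|$ small enough that $|\Delta_my-m|\le|m|/2$ for all $m$.

Every $z\in\R^d$ then lies within $3\mu$ of $y(\Lambda)$. Indeed, let $y(x)$ be a nearest point, at distance $r$, and choose $m\in\Lambda$ within $\mu$ of $z-y(x)$. Then $r\le|z-y(x+m)|\le\mu+(r+\mu)/2$.

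Fix a smooth function $\zeta\ge0$ that is positive exactly on $\{|z|<4\mu\}$, and let $M=\{m\in\Lambda:|m|\le16\mu\}$. For $p=(p_m)_{m\in M}$ with $p_0=0$, close to $p^I=(m)_{m\in M}$, define
\[
e(p)=\int\frac{\zeta(z)}{\sum_{m\in M}\zeta(z-p_m)}\ \min_{m\in M}\psi(|z-p_m|^2)\,dz .
\]
The denominator is positive on the support of $\zeta$. By dominated convergence, each first derivative of $e$ is a sum of integrals of $C^1$ functions over the Voronoi cells of the points $p_m$. The bisectors between one point and distinct other points are distinct, so Eq.\ \eqref{eq:transport} shows that $e$ is $C^2$.

The functions $\zeta(z-y(x))/\sum_{x'}\zeta(z-y(x'))$ form a partition of unity. If $|z-y(x)|<4\mu$ and $m\notin M$, then $|z-y(x+m)|>4\mu$. Such a point enters neither the denominator nor the minimum. Since $\det A=1$, we obtain
\begin{equation}\label{eq:local}
|V|\,D(y(\Lambda))=\Av e(p^A+h),\qquad p^A=(Am)_{m\in M},\quad h=(\Delta_mu)_{m\in M}.
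\end{equation}

Let $H$ be the Hessian of $e$ at $p^I$. Expand Eq.\ \eqref{eq:local} about $p^A$. The linear term vanishes because $\Av h=0$. As the Hessian of $e$ is continuous,
\[
|V|\,D(y(\Lambda))=|V|\,D(A\Lambda)+\tfrac12\Av H(h,h)+o(1)\Av|h|^2 ,
\]
where $o(1)\to0$ as $\|y\|\to0$, uniformly in the period. Writing each $m\in M$ as a sum of elements of $\cR$ gives $\Av|h|^2\le CN(u)$. For part (i) it remains to show that $\Av H(h,h)=Q(u)$.

\emph{Step 2: the second variation.} By Eq.\ \eqref{eq:local}, $\Av H(h,h)$ is the second derivative at $t=0$ of $|V|\,D(\{x+tu(x)\})$. Put $f_x(z,t)=\psi(|z-x-tu(x)|^2)$. The first derivative is $\Av\int_{V_x(t)}\partial_tf_x$, where $V_x(t)$ is the Voronoi cell of $x+tu(x)$. At $t=0$, the facet between $x$ and $x+n$ has outward velocity $-(\partial_tf_x-\partial_tf_{x+n})/|\nabla f_x-\nabla f_{x+n}|$. Applying Eq.\ \eqref{eq:transport} and combining the two sides of each facet gives
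\begin{equation}\label{eq:second}
\Av H(h,h)=\Av\int_{x+V}\partial_t^2f_x-\frac12\sum_{n\in\cR}\Av\int_{x+n/2+F_n}\frac{(\partial_tf_x-\partial_tf_{x+n})^2}{|\nabla f_x-\nabla f_{x+n}|}.
\end{equation}

Write $u=u(x)$ and $u^+=u(x+n)$, and write points of the facet as $z=x+n/2+v$. The function $\partial_t^2f_x$ is the second spatial derivative of $f_x$ in the direction $u$. By the divergence theorem,
\[
\int_{x+V}\partial_t^2f_x=\sum_{n\in\cR}\int_{F_n}2\Psi_n(v)\,\big((\tfrac n2+v)\cdot u\big)\frac{n\cdot u}{|n|}\,dv=\sum_{n\in\cR}a_n(n\cdot u)^2 .
\]
The term linear in $v$ vanishes because $F_n$ is symmetric and $\Psi_n$ is even. On the facet,
\[
|\nabla f_x-\nabla f_{x+n}|=2\Psi_n|n|,\qquad
\partial_tf_x-\partial_tf_{x+n}=-2\Psi_n\big(\tfrac n2\cdot(u+u^+)-v\cdot\Delta_nu\big).
\]
By the same symmetry, the facet integral in Eq.\ \eqref{eq:second} equals
\[
2a_n\big[\tfrac14(n\cdot(u+u^+))^2+C_n(\Delta_nu)\big].
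\]
Finally, $\Av(n\cdot u)^2=\Av(n\cdot u^+)^2$, so
\[
\Av(n\cdot u)^2=\tfrac14\Av(n\cdot(u+u^+))^2+\tfrac14\Av(n\cdot\Delta_nu)^2 .
\]
Substituting in Eq.\ \eqref{eq:second} yields $\Av H(h,h)=Q(u)$.

\emph{Step 3: part (ii).} Eq.\ \eqref{eq:local} gives $|V|D(A\Lambda)=e(p^A)$, which is $C^2$. Apply Step 2 to $u(x)=b\cos(\theta\cdot x)$ and $u(x)=b\sin(\theta\cdot x)$, which are periodic for a dense set of $\theta$, and add the results. With $H$ extended bilinearly and $h^\theta_m=(e^{i\theta\cdot m}-1)b$, we get
\begin{equation}\label{eq:symbol}
H(h^\theta,\overline{h^\theta})=\sum_{n\in\cR}|e^{i\theta\cdot n}-1|^2K_n(b).
\end{equation}
By continuity this holds for all $\theta$. Put $\theta=sk$, divide by $s^2$ and let $s\to0$. Then $H(h,h)=\sum_n(k\cdot n)^2K_n(b)$ for $h_m=(k\cdot m)b$. For $A=I+t\,bk^\top$ we have $\det A=1$ and $p^A=p^I+th$, which proves (ii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:simplex}}

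\begin{proof}
Expand $u(x)=\sum_\theta\hat u(\theta)e^{i\theta\cdot x}$ in the characters of its finite period group. For a real quadratic form $K$, Parseval's identity gives
\[
\Av K(\Delta_nu)=\sum_\theta|e^{i\theta\cdot n}-1|^2\big[K(\operatorname{Re}\hat u(\theta))+K(\operatorname{Im}\hat u(\theta))\big].
\]
The expression in the proposition is therefore a sum of terms $-\sum_{j<l}t_jt_l|z_j-z_l|^2$. Here $z_j=e^{i\theta\cdot x_j}$ and $t_j=g_j\cdot b$, with $b$ the real or imaginary part of $\hat u(\theta)$. Since $\sum_jt_j=0$, each term equals $|\sum_jt_jz_j|^2$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:criterion}}\begin{proof}
Let $P_n$ be the orthogonal projection onto $n^\perp$. By irreducibility, $C_n(\delta)=s_n|P_n\delta|^2/(d-1)$. The numbers $a=a_n$ and $s=s_n$ are constant on $S$. Put
\[
X=\frac14\sum_{n\in S}\Av(n\cdot\Delta_nu)^2,\qquad Z=\frac1{d-1}\sum_{n\in S}\Av|P_n\Delta_nu|^2 .
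\]
Let $g_i$ be the vector from the centroid of the simplex to its $i$th vertex, so that $|g_i|^2=\ell m/(2m+2)$. For an edge $n=g_j-g_i$, the vector $w=(g_i+g_j)/2$ is orthogonal to $n$ and satisfies $|w|^2=|g_i|^2-\ell/4=\kappa$. Moreover,
\[
-(g_i\cdot\delta)(g_j\cdot\delta)=\tfrac14(n\cdot\delta)^2-(w\cdot\delta)^2 .
\]

Apply Proposition \ref{prop:simplex} to every image of the simplex under $G$ and average. The image of $n$ is uniform on $S$. Given that image, the image of $w$ has a law that is invariant under its stabilizer. Hence $(w\cdot\delta)^2$ averages to $\kappa|P_n\delta|^2/(d-1)$, and $X\ge\kappa Z$. The result follows from
\begin{gather*}
\sum_{n\in S}\Av K_n(\Delta_nu)=a(X-sZ)\ge a\Big(1-\frac s\kappa\Big)X,\\
\sum_{n\in S}\Av|\Delta_nu|^2=\frac{4X}{\ell}+(d-1)Z\le\Big(\frac4\ell+\frac{d-1}\kappa\Big)X .\qedhere
\end{gather*}
\end{proof}

\section{Proofs for the four lattices}\label{app:lattices}

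We use the following facts from \citet[Chapters 4, 10, 21 and 23]{splag}.
\begin{itemize}
\item Scale $D_4$ and $E_8$ so that their roots have squared length 2. Then $\mu=1$, and $\cR$ is the set of roots, which is one $G$-orbit. The stabilizer of a root acts on its orthogonal complement as the Weyl group of type $B_3$ or $E_7$, respectively, and so acts irreducibly. The Voronoi cell of $D_4$ is a regular 24-cell.
\item Scale $\Lambda_{24}$ so that its minimal vectors have squared length 4. Then $\mu=\sqrt2$, by the theorem of Conway, Parker and Sloane. The set $\cR$ consists of the vectors of squared length 4 and 6, and each of these two shells is one $G$-orbit. The stabilizers $\mathrm{Co}_2$ and $\mathrm{Co}_3$ act on the orthogonal complements by their irreducible representations of degree 23.
\end{itemize}

\subsection{Proof of Proposition \ref{prop:coercive} for $D_4$, $E_8$ and $\Lambda_{24}$}

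\begin{proof}
By Corollary \ref{cor:criterion}, it suffices to verify Table \ref{tab:criterion}.

\emph{Facet moments.} Since $\psi$ is concave, $\Psi_n$ is a nonincreasing function of $|v|^2$. By Chebyshev's covariance inequality, $s_n$ is at most the unweighted mean of $|v|^2$ over $F_n$. The polytope $F_n$ lies in the centered ball of squared radius $\mu^2-\ell/4$ in $n^\perp$ and is not that ball. If $\varrho$ denotes its radial function, polar coordinates give
\[
s_n\le\frac{d-1}{d+1}\cdot\frac{\int\varrho^{d+1}}{\int\varrho^{d-1}}<\frac{d-1}{d+1}\Big(\mu^2-\frac\ell4\Big).
\]
This gives the last three bounds in the table. For $D_4$, the facet is a regular octahedron of squared circumradius $1/2$, on which the mean of $|v|^2$ is $\frac3{10}\cdot\frac12=\frac3{20}$.

\emph{Simplices.} We use standard coordinates. The points $0$ and $e_1+e_j$, $2\le j\le4$, form a regular tetrahedron in $D_4$. The points $0$, $(\frac12,\dots,\frac12)$ and $e_1+e_j$, $2\le j\le8$, form a regular 8-simplex in $E_8$. In both cases the squared edge length is 2.

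In $\Lambda_{24}$, the origin and the 24 permutations of $(-3,1^{23})/\sqrt8$ form a regular 24-simplex of squared edge length 4. For the last row, take a word of weight 12 in the Golay code that avoids the first coordinate. Let $x$ equal $2/\sqrt8$ on its support and zero elsewhere, and let $x'=(5,1^{23})/\sqrt8$. Both vectors lie in $\Lambda_{24}$, and $|x|^2=|x'|^2=|x-x'|^2=6$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:coercive} for BCC}

\begin{proof}
Take $\Lambda=\{x\in\mathbb Z^3:x_1\equiv x_2\equiv x_3\bmod 2\}$. Then $V=\{z:|z_i|\le1,\ \sum_i|z_i|\le3/2\}$, and $\cR$ consists of six long vectors $\pm2e_i$ and eight short vectors $(\pm1,\pm1,\pm1)$.

The facet of a long vector is a square of side $1/\sqrt2$. It has $a_n=1/4$ and variance $1/24$ in each tangent direction. The facet of a short vector is a regular hexagon of the same side. It has $a_n=3/4$ and variance $5/48$ in each tangent direction. Thus
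\[
K_{\pm2e_i}(\delta)=\frac{\delta_i^2}4-\frac{|\delta|^2-\delta_i^2}{96},\qquad
K_n(\delta)=\frac{41}{192}(n\cdot\delta)^2-\frac5{64}|\delta|^2\quad(n\text{ short}).
\]

Apply Proposition \ref{prop:simplex} with
\[
\begin{array}{llll}
x_0=(0,0,0),&x_1=(2,0,0),&x_2=(1,1,1),&x_3=(1,1,-1),\\
g_0=(-2,-1,0),&g_1=(2,-1,0),&g_2=(0,1,2),&g_3=(0,1,-2).
\end{array}
\]
The long edge $x_0x_1$ carries the form $4\delta_1^2-\delta_2^2$. Its average over the stabilizer of $2e_1$ is $4\delta_1^2-\frac12(|\delta|^2-\delta_1^2)$. The short edge $x_0x_2$ carries $(2\delta_1+\delta_2)(\delta_2+2\delta_3)$. Its average over the stabilizer of $n=(1,1,1)$ is $\frac43(n\cdot\delta)^2-|\delta|^2$. The other long edge and the other three short edges, together with their forms, are images of these under $G$.

Averaging over $G$ gives each long vector the weight $2/6$ and each short vector the weight $4/8$. After a further division by 6, we obtain $\sum_{n\in\cR}\Av L_n(\Delta_nu)\ge0$, where
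\[
L_{\pm2e_i}(\delta)=\frac{2\delta_i^2}9-\frac{|\delta|^2-\delta_i^2}{36},\qquad
L_n(\delta)=\frac{(n\cdot\delta)^2}9-\frac{|\delta|^2}{12}\quad(n\text{ short}).
\]
For long and short vectors, respectively, $K_n(\delta)-L_n(\delta)$ equals
\[
\frac{\delta_i^2}{36}+\frac5{288}(|\delta|^2-\delta_i^2)\qquad\text{and}\qquad
\frac{59}{576}(n\cdot\delta)^2+\frac{|\delta|^2}{192}.
\]
Both are at least $|\delta|^2/192$, so $Q(u)\ge N(u)/192$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Propositions \ref{prop:expansion}(i) and \ref{prop:coercive} give, for small strain,
\begin{equation}\label{eq:nonaffine}
D(y(\Lambda))\ge D(A\Lambda)+\frac{c_0}{4|V|}N(u).
\end{equation}
Write $A=Oe^B$, with $O$ orthogonal and $B$ in the space $\mathcal S$ of symmetric traceless matrices. Then $D(A\Lambda)=\gamma(B):=D(e^B\Lambda)$. The function $\gamma$ is $C^2$ near zero and invariant under conjugation by $G$. We show that it has a nondegenerate minimum at zero.

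For BCC, $\mathcal S$ is the sum of two irreducible $G$-modules of dimensions 2 and 3: the diagonal matrices and the matrices with zero diagonal.

For the other three lattices $\mathcal S$ is irreducible. Indeed, the matrices $nn^\top-|n|^2I/d$ with $n$ minimal span $\mathcal S$. For $D_4$ this is seen from the roots $e_i\pm e_j$. For $E_8$ and $\Lambda_{24}$ it follows from the $d$-simplices above, since a quadratic form is determined by its values on the edges of a $d$-simplex. Fix a minimal vector $n$. By transitivity, $nn^\top-|n|^2I/d$ has a nonzero projection onto each irreducible summand, and this projection is fixed by the stabilizer of $n$. That stabilizer acts irreducibly on $n^\perp$, so it fixes only a line in $\mathcal S$. There is thus only one summand.

In all four cases $\mathcal S$ has no nonzero invariant vector, so $\nabla\gamma(0)=0$. The Hessian $\nabla^2\gamma(0)$ is symmetric and commutes with $G$, so it is a scalar on each irreducible summand. Each summand contains a matrix $T=(bk^\top+kb^\top)/2$ with $b$ and $k$ nonzero and orthogonal. For BCC, take $(b,k)=(e_1+e_2,e_1-e_2)$ and $(b,k)=(e_1,e_2)$.

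Proposition \ref{prop:coercive}, applied to the sine and cosine waves in Eq.\ \eqref{eq:symbol}, gives
\[
\sum_{n\in\cR}|e^{i\theta\cdot n}-1|^2K_n(b)\ge c_0|b|^2\sum_{n\in\cR}|e^{i\theta\cdot n}-1|^2
\]
for all $\theta$. Setting $\theta=sk$ and letting $s\to0$ shows that $\sum_n(k\cdot n)^2K_n(b)>0$. For $A=I+t\,bk^\top$ we have $B=tT+O(t^2)$, so Proposition \ref{prop:expansion}(ii) gives $\nabla^2\gamma(0)(T,T)>0$.

The Hessian is therefore positive definite, and $D(A\Lambda)\ge D(\Lambda)+c|A^\top A-I|^2$ for $A$ near $I$. Since $|A-I|\le C\|y\|$, the theorem follows from Eq.\ \eqref{eq:nonaffine}.
\end{proof}

\subsection{Proof of Corollary \ref{cor:aperiodic}}

\begin{proof}
Fix $\eta\in(0,1)$ and a Lipschitz function $\chi:\R^d\to[0,1]$ that equals one on $B_1$ and zero outside $B_{1+\eta}$. Let $u_R(x)=\chi(x/R)u(x)$ and $Y_R=\{x+u_R(x):x\in\Lambda\}$. Since $u(x)=o(|x|)$, we have $|\Delta_nu_R|\le\varepsilon$ for large $R$. Repeat $u_R$ with a period much larger than $R$. Theorem \ref{thm:main} gives
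\[
\int_{\R^d}\big[\psi(\dist(z,Y_R)^2)-\psi(\dist(z,\Lambda)^2)\big]\,dz\ge0 .
\]
The integrand is bounded uniformly in $R$, because all the distances are at most $3\mu$. For large $R$ it vanishes outside $B_{(1+2\eta)R}$, and $\dist(z,Y_R)=\dist(z,Y)$ on $B_{(1-\eta)R}$. The lower limit in the statement is thus at least $D(\Lambda)-O(\eta)$. Let $\eta\to0$.
\end{proof}

\end{document}
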